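\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{prob}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\spn}{span}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Grnn}{\Gr_{k,n}^{\ge 0}}

\title{Fixed loci and equivariant regularity for positive Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Karp showed that the cyclic shift map fixes exactly one point of the totally nonnegative Grassmannian. We show that the fixed locus of an arbitrary group of symmetries is a regular CW complex, whose cells are its nonempty intersections with the positroid cells. This covers Fraser's cyclic symmetry loci, and it proves the conjecture of Galashin and Pylyavskyy that the totally nonnegative orthogonal Grassmannian is a regular CW complex. We deduce this from a stronger result: if a finite group of symmetries preserves a positroid cell, then the closure of the cell is equivariantly and semialgebraically homeomorphic to the unit ball of an orthogonal representation. The proof is based on convexity and does not use the Poincar\'e conjecture.
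\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

\noindent Fix $0<k<n$. Let $\Gr_{k,n}(\CC)$ be the Grassmannian of $k$-planes in $\CC^n$, with Pl\"ucker coordinates $\Delta_I$ indexed by the $k$-subsets of $\{1,\dots,n\}$. Its \emph{totally nonnegative part} $\Grnn$ consists of the points having a nonnegative vector of Pl\"ucker coordinates. Sorting these points by which coordinates vanish gives Postnikov's decomposition \cite{Pos} of $\Grnn$ into \emph{positroid cells} $\Pi_f^{>0}$. We write $\Pi_f^{\ge0}$ for the closure of a cell; the labels $f$ are recalled in Section~\ref{sec_curves}.

By a \emph{symmetry} we mean an automorphism of the variety $\Gr_{k,n}(\CC)$ which maps $\Grnn$ onto itself. The basic example is the \emph{cyclic shift map} $\sigma$, which rotates the indices of the Pl\"ucker coordinates. Other examples come from reflecting the indices, from rescaling the coordinates of $\CC^n$ by positive numbers, and, when $n=2k$, from the \emph{duality} $\Delta_I\leftrightarrow\Delta_{I^c}$. We write $Y^\Gamma$ for the set of points of $Y$ fixed by a group $\Gamma$.

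Karp \cite[Theorem 1.1]{Kar} proved that exactly one of the $\binom nk$ fixed points of $\sigma$ is totally nonnegative. Fraser \cite{Fra} went on to the powers of $\sigma$. He described their complex fixed loci, decomposed the totally nonnegative fixed locus into open cells, and showed that this space as a whole is a closed ball. We determine the topology of every cell closure, for every group of symmetries. Recall that a CW complex is \emph{regular} if the closure of each cell is homeomorphic to a closed ball, with the cell corresponding to the interior.

\begin{thm}\label{thm_fixed}
Let $\Gamma$ be any group of symmetries. Then $(\Grnn)^\Gamma$ is a regular CW complex whose cells are the nonempty sets $(\Pi_f^{>0})^\Gamma$. The closure of such a cell is $(\Pi_f^{\ge0})^\Gamma$, and is semialgebraically homeomorphic to a closed ball.

If $\Gamma$ is finite, then $(\Pi_f^{>0})^\Gamma$ is nonempty if and only if $\Gamma$ preserves $\Pi_f^{>0}$. In particular, $(\Grnn)^\Gamma$ is then a closed ball.
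\end{thm}

For the group generated by $\sigma$, this is the existence and uniqueness of Karp's totally nonnegative fixed point. For the group generated by duality, it is a conjecture of Galashin and Pylyavskyy \cite[Conjecture 9.1]{GP}, which arose from the planar Ising model. For the trivial group, it is Postnikov's conjecture, proved by Galashin, Karp, and Lam \cite{GKLb}. Even there it adds something, because their homeomorphisms come from the topological Poincar\'e conjecture, while ours are semialgebraic.

We obtain Theorem~\ref{thm_fixed} by showing that the action on each closed cell can be made linear.

\begin{thm}\label{thm_linear}
Let $\Gamma$ be a group of symmetries preserving $\Pi_f^{>0}$. Suppose that $\Gamma$ is finite, or that it fixes a point of $\Pi_f^{>0}$. Then there are an orthogonal representation $W$ of $\Gamma$ and a $\Gamma$-equivariant semialgebraic homeomorphism from $\Pi_f^{\ge0}$ onto the closed unit ball of $W$, which takes $\Pi_f^{>0}$ onto the open unit ball.
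\end{thm}

The hypothesis cannot be weakened, since the center of the ball is a fixed point.

\begin{eg}
Let $k=2$ and $n=4$. The totally nonnegative fixed points of $\sigma^2$ with $\Delta_{\{1,3\}}\neq0$ are the row spans of the matrices
$$
\begin{bmatrix}1&b&0&-a\\0&a&1&b\end{bmatrix}\qquad(a,b\ge0).
$$
There is one more fixed point, whose only nonzero Pl\"ucker coordinate is $\Delta_{\{2,4\}}$. It compactifies the quadrant to a disk with two vertices and two edges. Inside this disk, the fixed locus of duality is the quarter circle $a^2+b^2=1$, and the fixed point of $\sigma$ is its midpoint $a=b=1/\sqrt2$.
\end{eg}

The key step is in Section~\ref{sec_curves}. Given a cell and a second cell in its boundary, we parametrize the first by Laurent polynomials with nonnegative coefficients, in such a way that both its boundary equations and a coordinate system for the second cell become monomials. In Section~\ref{sec_convex} we deduce by convexity that a certain invariant polynomial has just one critical point on the cell, and just one on each link. In Section~\ref{sec_balls} we turn this into a proof of both theorems. Section~\ref{sec_related} gives applications and discusses related work.

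\section{Exponential curves in positroid cells}\label{sec_curves}

\noindent In this section we construct the curves along which our functions will be convex.

\subsection{Background}
Represent $V\in\Gr_{k,n}(\CC)$ by a $k\times n$ matrix with columns $v_1,\dots,v_n$, and define $v_j$ for all $j\in\mathbb Z$ by $v_{j+n}=(-1)^{k-1}v_j$. Put
$$
f_V(i):=\min\{j\ge i: v_i\in\spn(v_{i+1},\dots,v_j)\}.
$$
The maps $f=f_V$ are the \emph{bounded affine permutations}: the bijections of $\mathbb Z$ with $f(i+n)=f(i)+n$, $i\le f(i)\le i+n$, and $\sum_{i=1}^n(f(i)-i)=kn$. The \emph{Grassmann necklace} of $f$ consists of the sets
$$
I_j(f):=\{f(i): i<j\le f(i)\}\subseteq\{j,\dots,j+n-1\}.
$$
The set $I_j(f_V)$ indexes the lexicographically first basis among $v_j,\dots,v_{j+n-1}$. Indices of Pl\"ucker coordinates are read modulo $n$. Let $\Pi_f^\circ:=\{V:f_V=f\}$, let $\Pi_f$ be its Zariski closure, and let $\Pi_f^{>0}:=\Pi_f^\circ\cap\Grnn$. We write $\widehat\Pi_f^{>0}$ for the cone of nonnegative Pl\"ucker vectors of points of $\Pi_f^{>0}$.

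\begin{thm}[Postnikov \cite{Pos}; Knutson, Lam, and Speyer {\cite[Section 5]{KLS}}]\label{thm_positroid}
Let $f$ be a bounded affine permutation.
\begin{enumerate}
\item[(i)] The variety $\Pi_f^\circ$ is smooth and irreducible, and $\Pi_f^{>0}$ is a nonempty open subset of its real points. All points of $\Pi_f^{>0}$ have the same support $\cM_f:=\{I:\Delta_I\ne0\}$, which determines $f$.
\item[(ii)] We have $\Pi_f=\bigsqcup_g\Pi_g^\circ$ and $\Pi_f^{\ge0}=\bigsqcup_g\Pi_g^{>0}$, where both unions are over the $g$ with $\cM_g\subseteq\cM_f$.
\item[(iii)] The ideal of $\Pi_f$ in the homogeneous coordinate ring of $\Gr_{k,n}(\CC)$ is generated by the $\Delta_I$ with $I\notin\cM_f$. The subset $\Pi_f^\circ\subseteq\Pi_f$ is defined by $\Delta_{I_1(f)}\cdots\Delta_{I_n(f)}\ne0$.
\end{enumerate}
\end{thm}

We also need two known facts about cluster coordinates.

\begin{thm}[\cite{Sco,OPS,LS,MS}]\label{thm_cluster}
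For every bounded affine permutation $g$, there are collections of $k$-subsets $\cC_g\subseteq\cC$ with the following properties.
\begin{enumerate}
\item[(i)] We have $\cC_g\subseteq\cM_g$, and $(\Delta_K)_{K\in\cC_g}$ is a diffeomorphism $\widehat\Pi_g^{>0}\to\R_{>0}^{\cC_g}$.
\item[(ii)] The collection $\cC$ contains the $n$ cyclic intervals. The $\Delta_K$ with $K\in\cC$ are algebraically independent, and every Pl\"ucker coordinate on $\Gr_{k,n}(\CC)$ is a Laurent polynomial in them with nonnegative coefficients.
\end{enumerate}
\end{thm}

Namely, let $\cC_g$ be the set of face labels of a reduced plabic graph for $g$. Then (i) is the positive part of \cite[Theorem 7.1]{MS}. By \cite{OPS}, $\cC_g$ is weakly separated, and any maximal weakly separated collection $\cC\supseteq\cC_g$ is an extended cluster in Scott's cluster structure \cite{Sco}. Every Pl\"ucker coordinate is a cluster variable or a frozen variable, so (ii) follows from the positivity theorem of \cite{LS}.

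\subsection{Degenerating a cluster}
A cluster $\cC$ parametrizes the top cell. We now degenerate this parametrization to an arbitrary cell, with no compatibility required between the cell and $\cC$. A \emph{monomial} will mean a Laurent monomial with a positive coefficient.

\begin{prop}\label{prop_param}
Let $\cC$ satisfy Theorem~\ref{thm_cluster}(ii), let $m:=|\cC|$, and let $f$ be any bounded affine permutation. Then there are Laurent polynomials $P_I(t_1,\dots,t_m)$ with nonnegative coefficients, and monomials $y_1,\dots,y_m$ in the variables $\Delta_I$ $(I\in\cM_f)$, such that:
\begin{enumerate}
\item[(i)] $P:=(P_I)_I$ satisfies the Pl\"ucker relations, and $P(y(\Delta))=\Delta$ for all $\Delta\in\widehat\Pi_f^{>0}$;
\item[(ii)] $P_I$ is a monomial if $I\in\cC\cap\cM_f$, or if $I=I_j(f)$ for some $j$.
\end{enumerate}
\end{prop}

Since the coefficients are nonnegative, (i) implies that $P_I\ne0$ exactly when $I\in\cM_f$.

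\begin{proof}
We use induction on the number of inversions of $f$, counted modulo translation by $n$. If there are none, then $f(i)=i+k$ and the necklace consists of the cyclic intervals. In this case take $y=(\Delta_K)_{K\in\cC}$, and take $P$ from Theorem~\ref{thm_cluster}(ii).

Otherwise, choose $i$ with $f(i)>f(i+1)$. Let $h$ be obtained from $f$ by exchanging these two values periodically, so that $h$ has one inversion fewer. For $V\in\Pi_f^{>0}$ and $a>0$, define $V(a)$ by replacing $v_{j+1}$ with $v_{j+1}+av_j$ for all $j\equiv i\pmod n$. This is the operation of adding a bridge \cite{ABC}. We have
\begin{equation}\label{eq_bridge}
\Delta_I(V(a))=\begin{cases}\Delta_I(V)+a\Delta_{(I\setminus\{i+1\})\cup\{i\}}(V),&\text{if $i+1\in I$ and $i\notin I$},\\ \Delta_I(V),&\text{otherwise,}\end{cases}
\end{equation}
so $V(a)$ is totally nonnegative. The span of a run of consecutive columns is unchanged unless the run begins at an index congruent to $i+1$. Hence the necklace is unchanged at all $j\not\equiv i+1$, and $f_{V(a)}$ is either $f$ or $h$. It is not $f$, because $v_i\in\spn(v_{i+1}+av_i,v_{i+2},\dots,v_{f(i+1)})$. Thus $V(a)\in\Pi_h^{>0}$, and $I_j(h)=I_j(f)$ for $j\not\equiv i+1$.

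Let $P^h$ and $y^h$ be given by induction. By \eqref{eq_bridge}, for each $I\in\cM_h$ the leading term of $\Delta_I(V(a))$ as $a\to0$ is $a^e\Delta_J(V)$, where $e\in\{0,1\}$ and $J\in\cM_f$ do not depend on $V$. Therefore
$$
y^h_r(\Delta(V(a)))=a^{w_r}\,y_r(\Delta(V))\,(1+o(1))\qquad(1\le r\le m)
$$
for some integers $w_r$ and monomials $y_r$ in the $\Delta_J$ $(J\in\cM_f)$, also independent of $V$. Give $t_r$ the weight $w_r$. The quantity $P^h_I(y^h(\Delta(V(a))))=\Delta_I(V(a))$ is a sum of positive terms, and it tends to $\Delta_I(V)$. So $P^h_I$ has no terms of negative weight, and its part of weight zero,
$$
P_I(t):=\lim_{a\to0}P^h_I(a^{w_1}t_1,\dots,a^{w_m}t_m),
$$
satisfies $P_I(y(\Delta(V)))=\Delta_I(V)$. The Pl\"ucker relations pass to the limit, which proves (i).

If $I\in\cM_f$ and $P_I^h$ is a monomial, then so is $P_I$. This proves (ii) except for $I=I_{i+1}(f)$. Put $c:=f(i+1)$ and $d:=f(i)$. If $c=i+1$ then $I_{i+1}(f)=I_{i+2}(f)$, and if $d=i+n$ then $I_{i+1}(f)=I_i(f)$ modulo $n$. So we may assume that $i+1<c<d<i+n$. Then $I_i(f)$ contains $i$ and $i+1$, but not $c$ or $d$. With $J:=I_i(f)\setminus\{i,i+1\}$, we have
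$$
I_{i+1}(f)=J\cup\{i+1,d\},\qquad I_{i+2}(f)=J\cup\{c,d\}.
$$
The set $J\cup\{i+1,c\}$ lexicographically precedes $I_{i+1}(f)$, so it is not in $\cM_f$. The three-term Pl\"ucker relation for $J$ and $i,i+1,c,d$ therefore reduces to
$$
P_{J\cup\{i,c\}}\,P_{I_{i+1}(f)}=P_{I_i(f)}\,P_{I_{i+2}(f)}.
$$
The right-hand side is a monomial. Hence $P_{I_{i+1}(f)}$ is a unit in the ring of Laurent polynomials, and so is a monomial.
\end{proof}

\begin{defn}
Fix $P$ as in Proposition~\ref{prop_param}. An \emph{exponential curve} is a curve of the form
$$
s\mapsto P(t_1e^{\delta_1s},\dots,t_me^{\delta_ms})\in\widehat\Pi_f^{>0}\qquad(t\in\R_{>0}^m,\ \delta\in\R^m),
$$
or its image in $\Pi_f^{>0}$. Primes will denote derivatives with respect to $s$.
\end{defn}

\begin{lem}\label{lem_curves}
Exponential curves have the following properties.
\begin{enumerate}
\item[(i)] Any two points of $\Pi_f^{>0}$ are joined by an exponential curve, and any tangent vector to $\Pi_f^{>0}$ is the velocity of one.
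\item[(ii)] Along an exponential curve, each $\Delta_I$ with $I\in\cM_f$ is a positive linear combination of functions $e^{\alpha s}$. If $I\in\cC\cap\cM_f$, then $\log\Delta_I$ is affine in $s$.
\item[(iii)] If $Q$ is a product of Pl\"ucker coordinates with no zero on $\Pi_f^\circ$, then $\log Q$ is affine along every exponential curve.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) holds because $y$ is a smooth right inverse of $P:\R_{>0}^m\to\widehat\Pi_f^{>0}$, and (ii) is immediate. By Proposition~\ref{prop_param} and Theorem~\ref{thm_positroid}(iii), $P(t)$ represents a point of $\Pi_f^\circ$ for every $t\in(\CC^\times)^m$. So in (iii), the Laurent polynomial $Q\circ P$ has no zero on $(\CC^\times)^m$, and must be a monomial.
\end{proof}

\section{Convexity on cells and links}\label{sec_convex}

\noindent In this section we prove that an invariant polynomial has a single critical point on a cell, and on each of its links. We use standard facts about semialgebraic sets from \cite{BCR}; \emph{Nash} means smooth and semialgebraic.

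Fix $f$ and positive constants $b_I$ for $I\in\cM_f$. Put
$$
S:=\sum_{I\in\cM_f}b_I\Delta_I,\qquad p_I:=\frac{b_I\Delta_I}{S}.
$$
The coordinates $p=(p_I)$ embed $X:=\Pi_f^{\ge0}$ in the affine space $A:=\{p\in\R^{\cM_f}:\sum_Ip_I=1\}$, and the cells of $X$ are Nash submanifolds of $A$. Write $X^\circ:=\Pi_f^{>0}$ and $\partial X:=X\setminus X^\circ$. Let $\Gamma$ be a group of permutations of the coordinates $p_I$ which preserves $X$. We will see that Theorem~\ref{thm_linear} reduces to this situation. Define the $\Gamma$-invariant polynomial
$$
N:=\prod_{\gamma\in\Gamma}\prod_{j=1}^np_{\gamma(I_j(f))},
$$
of degree $D:=n|\Gamma|$.

The group $\Gamma$ preserves $\partial X$, which is the part of $X$ where some coordinate vanishes. So it preserves the Zariski closures of $X$ and $\partial X$ in $\mathbb P(\CC^{\cM_f})$. By Theorem~\ref{thm_positroid}, these are $\Pi_f$ and $\Pi_f\setminus\Pi_f^\circ$. Thus $\Gamma$ preserves $\Pi_f^\circ$, and none of the $\Delta_{\gamma(I_j(f))}$ has a zero there. It follows that the zero set of $N$ in $X$ is $\partial X$. Also, by Lemma~\ref{lem_curves}(iii), for any choice of $\cC$ we have
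\begin{equation}\label{eq_N}
(\log N)''=-D(\log S)''\quad\text{along every exponential curve.}
\end{equation}

\subsection{The cell}

\begin{prop}\label{prop_global}
The function $N$ has exactly one critical point on $X^\circ$, and it is a nondegenerate maximum.
\end{prop}

\begin{proof}
Since $X$ is compact and $N$ vanishes on $\partial X$, a maximum is attained in $X^\circ$. Along an exponential curve, $S=\sum_ra_re^{\alpha_rs}$ with all $a_r>0$. By the Cauchy--Schwarz inequality, $(\log S)''>0$ everywhere unless all the $\alpha_r$ are equal, in which case the curve is constant in $X^\circ$. So by \eqref{eq_N}, $(\log N)''<0$ along every nonconstant exponential curve in $X^\circ$. Uniqueness and nondegeneracy now follow from Lemma~\ref{lem_curves}(i).
\end{proof}

\subsection{Estimates near a boundary point}
Fix $x\in\partial X$, and let $\Pi_g^{>0}$ be the cell containing it. Define the polynomial
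\begin{equation}\label{eq_F}
F(p):=|p-x|^2+\sum_{I\in\cM_f\setminus\cM_g}p_I.
\end{equation}
It is invariant under the stabilizer of $x$, and $F\ge|p-x|^2$ on $X$. The linear term is what will make $F$ convex.

Choose $\cC_g\subseteq\cC$ as in Theorem~\ref{thm_cluster}, and use this $\cC$ to define the exponential curves in $X^\circ$. These choices need not respect $\Gamma$. Fix $K_0\in\cC_g$ and put
$$
u_K:=\log\frac{p_K}{p_{K_0}}-\log\frac{x_K}{x_{K_0}}\quad(K\in\cC_g\setminus\{K_0\}),\qquad z_I:=\frac{p_I}{p_{K_0}}\quad(I\in\cM_f\setminus\cM_g).
$$
These functions are defined and continuous on an open subset of $X$ containing $X^\circ$ and $\Pi_g^{>0}$, and $u$ restricts to a diffeomorphism $\Pi_g^{>0}\to\R^d$, where $d:=|\cC_g|-1$.

By Theorem~\ref{thm_positroid}(i) and (iii), the differentials at $x$ of the functions $\Delta_I/\Delta_{K_0}$ $(I\notin\cM_g)$ on the real Grassmannian have common kernel $T_x\Pi_g^{>0}$. So these functions, together with $u$, define an immersion at $x$, which has a smooth local left inverse. Those with $I\notin\cM_f$ vanish on $X$. Hence there is a smooth $A$-valued map $\Phi$, defined near the origin, such that
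\begin{equation}\label{eq_Phi}
p=\Phi(u,z)\quad\text{on a neighborhood of $x$ in $X$.}
\end{equation}
The partial derivative $\partial_u\Phi(0)$ is an isomorphism from $\R^d$ onto $T_x\Pi_g^{>0}$. On the same neighborhood, $F$ agrees with
$$
\widetilde F(u,z):=|\Phi(u,z)-x|^2+\Phi_{K_0}(u,z)\sum_Iz_I,
$$
and we have
\begin{equation}\label{eq_Fderiv}
\partial_u\widetilde F(0)=0,\qquad\partial_{z_I}\widetilde F(0)=x_{K_0}>0,\qquad\partial_u^2\widetilde F(0)\text{ is positive definite.}
\end{equation}

Along an exponential curve, define $E:=|u'|^2+\sum_Iz_I''$.

\begin{lem}\label{lem_estimates}
Let $\pi$ be a smooth vector-valued function defined near $x$ in $A$. There are a neighborhood $U$ of $x$ in $X$ and constants $\kappa,C>0$ such that, whenever an exponential curve is at a point of $U$,
$$
F''\ge\kappa E,\qquad|\pi''|\le CE,\qquad|(\log N)''|\le CE.
$$
Moreover, $E\ge0$, and $E>0$ at such a point if the velocity of the curve in $X^\circ$ is nonzero.
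\end{lem}

\begin{proof}
By Lemma~\ref{lem_curves}(ii), $u''=0$ and each $z_I$ is a positive combination of exponentials. Hence $z_I''\ge0$, and $(z_I')^2\le z_Iz_I''$ by the Cauchy--Schwarz inequality. In particular $E\ge0$. If $E=0$, then $u'=z'=0$, so $p'=0$ by \eqref{eq_Phi}.

We also get $|z'|^2=o(1)E$, where $o(1)$ tends to zero as the point tends to $x$, uniformly over all exponential curves. So for any smooth function $\varphi$ defined near the origin, the chain rule gives
$$
\varphi(u,z)''=\sum_I\partial_{z_I}\varphi(0)\,z_I''+\partial_u^2\varphi(0)(u',u')+o(1)E.
$$
Taking $\varphi=\widetilde F$ and using \eqref{eq_Fderiv} gives the first estimate. Taking the components of $\pi\circ\Phi$ gives the second. Finally, $\log\Delta_{K_0}$ is affine, so \eqref{eq_N} says that $(\log N)''=D(\log p_{K_0})''$. Taking $\varphi=\log\Phi_{K_0}$ gives the third estimate.
\end{proof}

Next we show that the curves we need stay near $x$, and that we can move inside $X^\circ$ in directions parallel to $\Pi_g^{>0}$.

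\begin{lem}\label{lem_move}
The following statements hold.
\begin{enumerate}
\item[(i)] Given a neighborhood $U$ of $x$ in $X$, there is $r>0$ such that any path in $X^\circ$ which starts close enough to $x$, and along which $|u|+\sum_Iz_I<r$, stays in $U$. In particular, an arc of an exponential curve with both ends close enough to $x$ stays in $U$.
\item[(ii)] For each $V\in X^\circ$ there is a smooth map $\psi_V:\R^d\to X^\circ$ with $\psi_V(0)=V$ and $u(\psi_V(v))=u(V)+v$, such that the first derivatives of all the functions $\log p_I\circ\psi_V$ are bounded independently of $V$ and $v$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $B\subseteq U$ be a compact neighborhood of $x$ on which \eqref{eq_Phi} holds. Then $x$ is the only zero of $|u|+\sum_Iz_I$ in $B$. So this function is at least some $r>0$ on the frontier of $B$ in $X$, and a path as in the statement which starts in $B$ cannot leave $B$. The last assertion follows because $|u|+\sum_Iz_I$ is convex along exponential curves.

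(ii) Since $P_K$ is a monomial for $K\in\cC_g$, the map $u\circ P$ is an affine function of $\log t$. Its image is $u(X^\circ)$, whose closure contains $u(\Pi_g^{>0})=\R^d$. So this affine function is surjective. Choose a linear right inverse $\delta:\R^d\to\R^m$ of its linear part. If $P(t)$ represents $V$, let $\psi_V(v)$ be represented by $P(t_1e^{\delta_1(v)},\dots,t_me^{\delta_m(v)})$. The derivative of $\log P_I$ or of $\log(S\circ P)$ with respect to $\log t$ is a convex combination of finitely many fixed exponent vectors. This gives the uniform bound.
\end{proof}

\subsection{Links}

\begin{defn}
A \emph{slice} is a locally closed Nash submanifold $\Sigma\subseteq A$ of pure dimension which is transverse to every cell of $X$. For example, $A$ itself is a slice.
\end{defn}

\begin{prop}\label{prop_local}
Let $\Sigma$ be a slice containing $x$. For all sufficiently small $\epsilon>0$, the set $\Sigma_\epsilon:=\Sigma\cap\{F=\epsilon\}$ is a slice of dimension one less than $\Sigma$, and $\Sigma_\epsilon\cap X$ is compact. Moreover, $N$ has exactly one critical point on $\Sigma_\epsilon\cap X^\circ$, and it is a nondegenerate maximum.
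\end{prop}

\begin{proof}
A Nash function has finitely many critical values. So every small $\epsilon>0$ is a regular value of $F$ on $\Sigma$ and on the intersection of $\Sigma$ with each cell, which means that $\Sigma_\epsilon$ is a slice of one lower dimension. The set $\Sigma_\epsilon\cap X$ lies within distance $\sqrt\epsilon$ of $x$, and $\Sigma$ is locally closed, so this set is compact for small $\epsilon$.

Near $x$, write $\Sigma=\{\pi=0\}$ for a smooth submersion $\pi$. By transversality, the linear map $T:=\partial_u(\pi\circ\Phi)(0)$ is surjective.

\emph{Step 1: a critical point exists.} Let $V\in X^\circ$ tend to $x$. By Lemma~\ref{lem_move}(ii), $z\circ\psi_V$ tends to zero in the $C^1$ sense on bounded sets. By Lemma~\ref{lem_move}(i), formula \eqref{eq_Phi} then applies to $\psi_V(v)$ for all $v$ in a fixed small ball about $0$. On this ball, $\pi\circ\psi_V$ converges in the $C^1$ sense to $v\mapsto\pi(\Phi(v,0))$, which vanishes at $0$ and has the surjective derivative $T$ there. By the inverse function theorem, $\pi\circ\psi_V$ has a zero which tends to $0$. Thus $x$ lies in the closure of $\Sigma\cap X^\circ$. The semialgebraic set $F(\Sigma\cap X^\circ)$ therefore contains all small $\epsilon>0$. For such $\epsilon$, the maximum of $N$ on $\Sigma_\epsilon\cap X$ is positive, so it is attained in $X^\circ$.

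Now let $V$ be any critical point of $N$ on $\Sigma_\epsilon\cap X^\circ$. There are Lagrange multipliers $\lambda$ and $\mu$ such that
\begin{equation}\label{eq_lagrange}
d\log N=\lambda\,dF+\mu\cdot d\pi\quad\text{on }T_VX^\circ.
\end{equation}
The limits below are taken as $\epsilon\to0$, uniformly over such $V$.

\emph{Step 2: $\lambda\to+\infty$.} Suppose not. Then for some $\lambda_0$, the point $x$ is in the closure of the semialgebraic set of points of $\Sigma\cap X^\circ$ where $dN/N=\lambda\,dF$ holds on the tangent space of $\Sigma\cap X^\circ$ for some $\lambda\le\lambda_0$. The curve selection lemma gives a Nash arc $\beta(s)$ in this set which tends to $x$ as $s\to0^+$. The function $F\circ\beta$ is positive, semialgebraic, and tends to $0$, so it is increasing for small $s$. Hence $(\log N-\lambda_0F)\circ\beta$ is nonincreasing for small $s$, and so is bounded below as $s\to0^+$. This contradicts $N(x)=0$.

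\emph{Step 3: $|\mu|=o(\lambda)$.} For a unit vector $v\in\R^d$, let $\xi\in T_VX^\circ$ be the derivative of $\psi_V$ at $0$ in the direction $v$. By Lemma~\ref{lem_move}(ii), $du(\xi)=v$, $dz(\xi)=o(1)$, and $d\log N(\xi)=O(1)$. By \eqref{eq_Phi} and \eqref{eq_Fderiv}, it follows that $dF(\xi)=o(1)$ and $d\pi(\xi)=Tv+o(1)$. So \eqref{eq_lagrange} gives
$$
|\mu\cdot Tv|\le O(1)+o(1)\lambda+o(1)|\mu|.
$$
Since $T$ is surjective and $\lambda\to+\infty$, we get $|\mu|=o(\lambda)$. (If $d=0$, then $\Sigma$ is open in $A$ and there is no $\mu$.)

\emph{Step 4: convexity.} Put $G:=\lambda F+\mu\cdot\pi-\log N$, so that $V$ is a critical point of $G$ on $X^\circ$. Take $U$ from Lemma~\ref{lem_estimates}. By Steps 2 and 3, for small $\epsilon$ we have
$$
G''\ge(\kappa\lambda-C|\mu|-C)E\ge E
$$
along every exponential curve in $U$. Join $V$ to any other point $V_1$ of $\Sigma_\epsilon\cap X^\circ$ by an exponential curve. By Lemma~\ref{lem_move}(i), the arc between them stays in $U$ when $\epsilon$ is small. Since $E$ is not identically zero on this arc, $G(V_1)>G(V)$. On $\Sigma_\epsilon\cap X^\circ$ we have $G=\lambda\epsilon-\log N$, so $N(V_1)<N(V)$. Thus every critical point is the strict maximum, and there is only one.

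Finally, every tangent vector at $V$ is the velocity of an exponential curve. So the Hessian of $G$ on $X^\circ$ is positive definite at the critical point $V$. Its restriction to $T_V(\Sigma_\epsilon\cap X^\circ)$ is the Hessian of $-\log N$ on $\Sigma_\epsilon\cap X^\circ$, which proves nondegeneracy.
\end{proof}

\section{Fixed points of symmetry groups}\label{sec_balls}

\noindent In this section we give a criterion for recognizing a ball with a linear action, and then prove Theorems~\ref{thm_fixed} and~\ref{thm_linear}.

\subsection{Recognizing a linear ball}
Let $H$ be a finite group acting orthogonally on a Euclidean space. In this subsection all sets are semialgebraic, and all maps are continuous and semialgebraic. An \emph{isomorphism} is an equivariant semialgebraic homeomorphism.

\begin{defn}
Let $L$ be an invariant set, and let $\partial L$ be an invariant closed subset. We call $(L,\partial L)$ a \emph{linear ball} if it is isomorphic to the pair formed by the closed unit ball and the unit sphere of an orthogonal representation of $H$.

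We say that $(L,\partial L)$ is \emph{collared at} $x\in\partial L$ if the following holds for the stabilizer $H_x$. There are an invariant open neighborhood $U$ of $x$ in $L$, an orthogonal representation $W$, and an isomorphism $(U,U\cap\partial L)\to(W\times\R_{\ge0},W\times\{0\})$ sending $x$ to the origin. Here $H_x$ acts trivially on $\R_{\ge0}$.
\end{defn}

We use the following theorem on triangulating functions.

\begin{thm}[Shiota {\cite[Section II.3]{Shi97}, \cite[Theorem 2.2]{Shi10}}]\label{thm_shiota}
Let $\cK$ be a finite simplicial complex and $\varphi:|\cK|\to\R$ a continuous semialgebraic function. Then there is a semialgebraic homeomorphism $\theta$ of $|\cK|$, mapping each simplex onto itself, such that $\varphi\circ\theta$ is piecewise linear.
\end{thm}

The next lemma is standard when $H$ is trivial. We include a proof to account for the action.

\begin{lem}\label{lem_tubes}
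Let $L$ be compact and invariant, and let $\varphi_1,\varphi_2:L\to\R_{\ge0}$ be invariant functions with the same zero set. The following hold for all sufficiently small $c>0$.
\begin{enumerate}
\item[(i)] The pairs $(\{\varphi_j\ge c\},\{\varphi_j=c\})$ for $j=1,2$ are isomorphic.
\item[(ii)] Suppose that the zero set is a single point $x$, lying in a given closed invariant set $Z\subseteq L$. Then $\{\varphi_1\le c\}$ is isomorphic to the cone over $\{\varphi_1=c\}$, with apex $x$ and cone parameter $\varphi_1/c$, in such a way that $Z$ corresponds to the cone over $Z\cap\{\varphi_1=c\}$. (The cone over the empty set is the apex.)
\end{enumerate}
\end{lem}

\begin{proof}
Using generators of the ring of invariant polynomials, realize the quotient map $q:L\to L/H$ semialgebraically. Choose a triangulation $L/H=|\cK|$ such that the size of the fibers of $q$ is constant on each open simplex, and such that the images of the zero set and of $Z$ are subcomplexes.

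Over an open simplex the stabilizers are locally constant, so $q$ is a trivial covering there. Each of its sections extends continuously to the closed simplex. Indeed, the set of limit values at a boundary point is connected, because the open simplex meets small balls in convex sets, and it lies in a finite fiber. The restriction of an extended section to an open face is one of the sections over that face. Consequently, any homeomorphism $\theta$ of $|\cK|$ preserving each simplex lifts to an automorphism of $L$, given by $\varsigma(a)\mapsto\varsigma(\theta(a))$ for each section $\varsigma$.

By Theorem~\ref{thm_shiota}, we may therefore assume that $\varphi_1$ and $\varphi_2$ are piecewise linear on $|\cK|$. After subdividing, both are affine on each simplex. Let $c$ be smaller than all of their nonzero values at vertices. In each simplex, consider the segments joining the face spanned by the vertices where the $\varphi_j$ vanish to the face spanned by the other vertices. Along each segment, both functions increase linearly from $0$ to a value above $c$.

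For (i), map each segment to itself by fixing its ends, sending the point where $\varphi_1=c$ to the point where $\varphi_2=c$, and interpolating linearly on both sides. Use the identity on simplices which contain no such segments. This is a homeomorphism of $|\cK|$ preserving each simplex, and its lift is the required isomorphism. For (ii), all the segments start at $q(x)$, and their lifts by the sections give the cone structure.
\end{proof}

\begin{lem}\label{lem_ball}
Let $L$ be compact and invariant, let $N:L\to\R_{\ge0}$ be invariant, and put $\partial L:=N^{-1}(0)$. Suppose that:
\begin{enumerate}
\item[(a)] $L\setminus\partial L$ is a Nash submanifold, on which $N$ is a Nash function with exactly one critical point $o$, and $o$ is a nondegenerate maximum;
\item[(b)] $(L,\partial L)$ is collared at every point of $\partial L$.
\end{enumerate}
Then $(L,\partial L)$ is a linear ball.
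\end{lem}

\begin{proof}
First we show that $L_c:=(\{N\ge c\},\{N=c\})$ is a linear ball for $0<c<N(o)$. The point $o$ is fixed by $H$. Orthogonal projection to the tangent space at $o$ is an equivariant Nash chart, in which $N$ is strictly concave near $o$. So for $c$ close to $N(o)$, the set $\{N\ge c\}$ is a convex body in this chart, and radial rescaling shows that $L_c$ is a linear ball.

For any $0<c_0<N(o)$, the set $N^{-1}(c_0)$ is a compact regular level set. The nearest point retraction $\rho$ onto it is equivariant and Nash on a neighborhood. By the inverse function theorem and compactness, for small $\eta>0$ the map $(\rho,N)$ is an isomorphism
$$
N^{-1}([c_0-\eta,c_0+\eta])\to N^{-1}(c_0)\times[c_0-\eta,c_0+\eta].
$$
So the isomorphism type of $L_c$ is locally constant in $c$, and hence constant.

Next we construct a global collar, following Connelly \cite{Con}. Let
$$
L^+:=(L\times\{0\})\cup(\partial L\times[-1,0]).
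$$
In a chart from (b), take a small closed ball of $W$ times a short interval, together with its $H$-translates. By compactness of $\partial L$, this gives finitely many compact invariant sets $B_j\subseteq\partial L$, with invariant subsets $B_j^\circ$ forming an open cover of $\partial L$, and equivariant embeddings $B_j\times[0,1]\to L$. Each embedding is the inclusion on $B_j\times\{0\}$, meets $\partial L$ only there, and maps $B_j^\circ\times[0,1)$ onto an open set. So we may regard $B_j\times[-1,1]$ as a subset of $L^+$.

Using distance functions, choose an invariant partition of unity $\chi_j$ on $\partial L$ with $\chi_j=0$ outside $B_j^\circ$. Put $\Lambda_j:=\chi_1+\dots+\chi_j$ and
$$
L^{(j)}:=(L\times\{0\})\cup\{(a,t):a\in\partial L,\ -\Lambda_j(a)\le t\le0\}.
$$
Define $L^{(j-1)}\to L^{(j)}$ by stretching $\{a\}\times[-\Lambda_{j-1}(a),1]$ affinely onto $\{a\}\times[-\Lambda_j(a),1]$ for $a\in B_j$, and by the identity elsewhere. This is an isomorphism. The composite of these maps is an isomorphism $(L,\partial L)\to(L^+,\partial L\times\{-1\})$.

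Finally, pull back the function $1+t$ from $L^+$ to a function $\varphi$ on $L$. Its zero set is $\partial L$, and $(\{\varphi\ge c\},\{\varphi=c\})$ is isomorphic to $(L,\partial L)$ for $0<c<1$. By Lemma~\ref{lem_tubes}(i), $(L,\partial L)$ is isomorphic to $L_c$ for small $c$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{prop}\label{prop_main}
In the setting of Section~\ref{sec_convex}, the pair $(X,\partial X)$ is a linear ball for $\Gamma$.
\end{prop}

\begin{proof}
We claim that if $\Sigma$ is a slice preserved by a subgroup $H\subseteq\Gamma$, then $(\Sigma\cap X,\Sigma\cap\partial X)$ is collared at every $x\in\Sigma\cap\partial X$. The case $\Sigma=A$, together with Proposition~\ref{prop_global} and Lemma~\ref{lem_ball}, proves the proposition.

We use descending induction on the codimension of $\Sigma$ in $A$. If the codimension is at least $\dim X^\circ$, then $\Sigma$ misses $\partial X$ by transversality, and there is nothing to prove. Otherwise, take $x\in\Sigma\cap\partial X$ and replace $H$ by $H_x$. The function $F$ in \eqref{eq_F} is then $H$-invariant. For small $\epsilon$, take the $H$-invariant slice $\Sigma_\epsilon$ from Proposition~\ref{prop_local}, and put
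$$
(L,\partial L):=(\Sigma_\epsilon\cap X,\Sigma_\epsilon\cap\partial X).
$$
This pair satisfies hypothesis (a) of Lemma~\ref{lem_ball} by Proposition~\ref{prop_local}, and hypothesis (b) by induction. So it is the linear ball of some representation $W$ of $H$.

Apply Lemma~\ref{lem_tubes}(ii) to $F$ on a compact invariant neighborhood of $x$ in $\Sigma\cap X$. For small $\epsilon$, it identifies $\Sigma\cap X\cap\{F<\epsilon\}$ with the open cone over $L$, and its intersection with $\partial X$ with the open cone over $\partial L$. The unit ball of $W$ is isomorphic to the upper unit hemisphere of $W\times\R$. Hence this pair of cones is isomorphic to $(W\times\R_{\ge0},W\times\{0\})$, which proves the claim.
\end{proof}

It remains to put an arbitrary group of symmetries in the required form.

\begin{lem}\label{lem_monomial}
Every symmetry acts on Pl\"ucker vectors by permuting the coordinates and rescaling them by positive numbers. In particular, it permutes the positroid cells.
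\end{lem}

\begin{proof}
The Pl\"ucker embedding is given by the complete linear system of the ample generator of the Picard group. So a symmetry is induced by an invertible matrix $M$ acting on Pl\"ucker vectors, unique up to a scalar. The matrix $M$ and its complex conjugate induce the same map on the Zariski dense set $\Grnn$. Hence they are proportional, and we may take $M$ to be real. The nonzero nonnegative Pl\"ucker vectors form a connected set, so after a change of sign $M$ maps this set onto itself. This set contains the standard basis vectors, so $M$ and $M^{-1}$ both have nonnegative entries. Such a matrix is a permutation matrix times a positive diagonal matrix.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm_linear})]
By Lemma~\ref{lem_monomial}, each element of $\Gamma$ acts on $\R^{\cM_f}$ by a permutation matrix times a positive diagonal matrix. Normalizing the determinant to be $\pm1$ makes this a linear action. It preserves the line through some $w\in\R_{>0}^{\cM_f}$. If $\Gamma$ is finite, we obtain $w$ by averaging any positive vector; otherwise we take the Pl\"ucker vector of the given fixed point. With $b_I:=1/w_I$, the group $\Gamma$ acts on $\Pi_f^{\ge0}$ by permuting the coordinates $p_I$. Now apply Proposition~\ref{prop_main} to the resulting finite permutation group.
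\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm_fixed})]
Suppose that $(\Pi_f^{>0})^\Gamma$ is nonempty. Then $\Gamma$ preserves $\Pi_f^{>0}$ by Lemma~\ref{lem_monomial}. Theorem~\ref{thm_linear} identifies $(\Pi_f^{\ge0})^\Gamma$ and $(\Pi_f^{>0})^\Gamma$ with the closed and open unit balls of $W^\Gamma$. By Theorem~\ref{thm_positroid}(ii), the boundary sphere is a union of other sets $(\Pi_g^{>0})^\Gamma$, necessarily of smaller dimension. There are finitely many cells, so they form a regular CW complex.

If $\Gamma$ is finite and preserves $\Pi_f^{>0}$, then the center of the ball in Theorem~\ref{thm_linear} is a fixed point. This applies to the top cell, whose closure is $\Grnn$.
\end{proof}

\section{Applications and related work}\label{sec_related}

\subsection{A combinatorial model}
Order the positroids $\cM_f$ by inclusion. The action of a finite group on this poset determines its action on the space.

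\begin{cor}\label{cor_model}
Let $\Gamma$ be a finite group of symmetries. Then $\Grnn$ is equivariantly and semialgebraically homeomorphic to the order complex of the poset of positroids. In particular, $\Gamma$ has a unique totally nonnegative fixed point if and only if the top cell is the only cell it preserves.
\end{cor}

\begin{proof}
We construct the homeomorphism by induction on the dimension of the cells, sending $\Pi_f^{\ge0}$ to the order complex of $\{\cM_g:\cM_g\subseteq\cM_f\}$. This complex is a cone with apex $\cM_f$. By Theorem~\ref{thm_linear}, $\Pi_f^{\ge0}$ is the cone over its boundary, equivariantly for its stabilizer. So we can extend the homeomorphism over one cell in each orbit by coning, and over the other cells by equivariance. The last statement follows from Theorem~\ref{thm_fixed}.
\end{proof}

Semialgebraically homeomorphic compact polyhedra are piecewise linearly homeomorphic \cite[Theorem 2.1]{Shi10}. So every semialgebraic triangulation of a closed cell in Theorem~\ref{thm_fixed} is a piecewise linear ball.

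\subsection{Cyclic symmetry loci}
The map $\sigma^\ell$ preserves $\Pi_f^{>0}$ exactly when $f(i+\ell)=f(i)+\ell$ for all $i$. For $\ell=1$ this forces $f(i)=i+k$. So Corollary~\ref{cor_model} recovers the existence and uniqueness of the totally nonnegative fixed point, which Karp \cite{Kar} obtained from moment curves and sign variation. For general $\ell$, the cells in Theorem~\ref{thm_fixed} are those of Fraser \cite{Fra}.

\begin{cor}
For all $k$, $n$, and $\ell$, Fraser's cell decomposition of $(\Grnn)^{\langle\sigma^\ell\rangle}$ is a regular CW complex.
\end{cor}

Our results concern only the totally nonnegative fixed points. For the complex fixed loci of $\sigma$ and its powers, see \cite{Kar,Fra}.

\subsection{The Ising model and isotropic Grassmannians}
Let $n=2k$. Duality sends $V$ to its orthogonal complement for the form $\sum_i(-1)^{i-1}v_iw_i$. Its fixed locus in $\Gr_{k,2k}^{\ge0}$ is the \emph{totally nonnegative orthogonal Grassmannian}
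$$
\{V\in\Gr_{k,2k}^{\ge0}:\Delta_I(V)=\Delta_{I^c}(V)\text{ for all }I\}.
$$
Galashin and Pylyavskyy \cite[Theorem 2.3]{GP} showed that this space is a closed ball. They also identified it, compatibly with the decomposition induced by the positroid cells, with the closure of the space of boundary correlation matrices of planar Ising networks with $k$ boundary vertices. Theorem~\ref{thm_fixed} proves \cite[Conjecture 9.1]{GP}:

\begin{cor}
The totally nonnegative orthogonal Grassmannian is a regular CW complex. Hence so is the closure of the space of planar Ising boundary correlation matrices.
\end{cor}

Composing duality with $\sigma^k$ gives the totally nonnegative Lagrangian Grassmannian associated with rotationally symmetric plabic graphs, which Shevchenko \cite{She} showed is a closed ball. Theorem~\ref{thm_fixed} shows that it is regular as well. Composing duality with the reflection $i\mapsto n+1-i$ gives the Lagrangian Grassmannian studied by Karpman \cite{Kpm}, where regularity was already known from \cite{GKLb}.

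The compactified space of planar electrical networks \cite{Lam18} has the same face poset as the Ising space, and is also expected to be regular \cite[Section 9]{GP}. We do not know how to realize it as a fixed locus, so our theorems do not cover it.

\begin{prob}
Is there an analogue of Proposition~\ref{prop_param} for the cells of the space of electrical networks?
\end{prob}

\subsection{Other approaches to regularity}
Two methods have been used most often to find balls in total positivity; see \cite{EK} for a comparison. Contractive flows \cite{GKLa} give the results of \cite{Fra,GP,She} on the total spaces above, but do not treat general cell closures. The atlas method of \cite{GKLb}, which builds on \cite{FS} and was developed further in \cite{BH,HX}, treats all cells of various spaces by combining local product structures, shellability, and the Poincar\'e conjecture. Lam's recent criterion for the amplituhedron \cite{Lam26} also uses the Poincar\'e conjecture. Our induction on links is modeled on that of \cite{GKLb}. The difference is that we recognize each link by its unique critical point, and this is compatible with a group action.

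The idea of finding a unique positive critical point by convexity in logarithmic coordinates is familiar from mirror symmetry; see Rietsch \cite{Rie} and Galkin \cite{Gal}. The curve selection argument in Proposition~\ref{prop_local} and the comparison of neighborhoods in Lemma~\ref{lem_tubes} are variants of classical arguments, for which see Durfee \cite{Dur}.

\end{document}
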